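\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\title{Self-dual metrics and Onofri's inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\ol}{\overline}
\newcommand{\ra}{\rightarrow}
\newcommand{\CP}{\mathbf{CP}}
\newcommand{\ddb}{i\partial\ol{\partial}}
\newcommand{\bp}{\mathbf p}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\proofend}{\hfill$\square$\vspace{3mm}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{definition}[prop]{Definition}

\begin{document}

\begin{abstract}
We study self-dual metrics on $n\CP^2$ whose twistor spaces contain a fundamental (half-anticanonical) divisor. Here $n$ is arbitrary and no symmetry is assumed. A general divisor of this kind is a quadric blown up at $n$ conjugate pairs of points on distinct fibers, and the metric attaches a weight in $(0,1)$ to each pair. We prove that, conversely, every choice of points and weights comes from exactly one twistor space. We deduce that every twistor space of $n\CP^2$ with a fundamental divisor, reducible or not, is a deformation of a LeBrun twistor space. The moduli space of these self-dual metrics is therefore connected for all $n$. The main ingredient is an a priori estimate for scalar-flat K\"ahler metrics on ruled surfaces, which comes from Onofri's inequality on the fibers and requires no bound on a Sobolev constant.
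\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A conformal structure on an oriented four-manifold is self-dual when its Weyl curvature has no anti-self-dual component. The known compact simply connected examples of positive scalar curvature live on the connected sums $n\CP^2$. For $n\le2$ they were classified by Y.S. Poon \cite{P86}. For general $n$ they were first obtained by gluing \cite{DF,Fl}, which gives metrics near an end of the moduli space, and then explicitly by C. LeBrun \cite{LB91} and D. Joyce \cite{J95}.

Global results on the moduli space have mostly relied on symmetry. LeBrun \cite{LB93} characterized his metrics by a semi-free circle action, and A. Fujiki \cite{F00} characterized those of Joyce by a torus action. N. Honda \cite{Hon07} found all self-dual metrics of positive scalar curvature on $3\CP^2$ with a Killing field, and concluded that they are deformations of one another. The hard part of his work is an inversion: each threefold allowed by the necessary conditions is shown to be a twistor space.

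We consider these two problems, connectedness and inversion, for every $n$ and without a Killing field. Let $Z$ be the twistor space and $F=(-1/2)K_Z$. A member of $|F|$ is called a {\em fundamental divisor}. Our only assumption is that one exists.

\begin{thm}\label{thm-conn}
Let $n\ge1$, and consider a self-dual conformal structure on $n\CP^2$ whose twistor space satisfies $|F|\ne\emptyset$. It can be joined to a LeBrun metric by a path of self-dual conformal structures, all of which have positive scalar curvature and satisfy $|F|\neq\emptyset$. In particular the moduli space of such structures is connected, and their twistor spaces form a single deformation class.
\end{thm}

The assumption holds for all the explicit metrics above, for the Moishezon twistor spaces studied in \cite{CK,Hon15,Hon18}, and for every twistor space with a divisor of degree one. For $n\le4$ it follows from positivity of the scalar curvature, by Riemann--Roch and Hitchin's vanishing theorem \cite{Hi80}. In Riemannian terms it says that the metric is conformally K\"ahler, for the reversed orientation, on some non-empty open set. Indeed, such K\"ahler metrics are parallel sections of a real-analytic connection \cite{DT}, and these continue over a simply connected manifold.

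Theorem \ref{thm-conn} is deduced from an inversion theorem. Let $\Delta$ be the unit disc, and let $Q=\CP^1\times\CP^1$ carry the real structure
$$\sigma(z,w)=(1/\ol z,\,-1/\ol w).$$
Put
$$\mathcal P_n=\left\{\bp=(z_j,w_j,a_j)_{j=1}^n\in\left(\Delta\times\CP^1\times(0,1)\right)^n\ :\ z_1,\dots,z_n\mbox{ are distinct}\right\}.$$
For $\bp\in\mathcal P_n$ let $S_\bp$ be the blow-up of $Q$ at the points $(z_j,w_j)$ and their conjugates. Let $E_j$ be the exceptional curve over $(z_j,w_j)$, and $X_\bp$ the part of $S_\bp$ where $|z|<1$. Suppose $S_\bp$ is embedded in a twistor space of $n\CP^2$ as a real fundamental divisor, with the fibers over $|z|=1$ being twistor lines. Then $X_\bp$ inherits a scalar-flat K\"ahler form $\omega$, which we scale so that the fibers have area $4\pi$. We call the twistor space, together with the embedding, a {\em realization} of $\bp$ if
$$\int_{E_j}\omega=4\pi a_j\qquad(1\le j\le n).$$

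\begin{thm}\label{thm-inv}
Every $\bp\in\mathcal P_n$ has a realization. It is unique up to isomorphism, and locally it depends real-analytically on $\bp$. If $w_1=\dots=w_n$, it is a LeBrun twistor space.
\end{thm}

Forgetting the coordinates on $Q$, the moduli space of these marked twistor spaces is thus $\mathcal P_n/(\mathrm{Aut}(\Delta)\times SO(3))$, of dimension $5n-6$ for $n\ge2$. Gluing methods concern small weights, or points which are far apart. Theorem \ref{thm-inv} has no such restriction.

\vspace{2mm}
For $n\ge4$ a general realization is not Moishezon, so there is no projective model in which to search for twistor lines. We use a continuity method instead, starting from LeBrun metrics and moving the points $w_j$.

Section \ref{s-kahler} recalls the K\"ahler metric attached to a fundamental divisor \cite{Pon} and determines its asymptotics. Section \ref{s-def} gives the local deformation theory. It adapts an argument with the Lichnerowicz operator due to LeBrun and Singer \cite{LS}; related vanishing theorems for ALE spaces are in \cite{KS,LM}.

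The difficulty is closedness. The usual compactness theory for self-dual metrics \cite{TV} assumes a bound on the Sobolev constant, and the Gauss--Bonnet formula supplies one only for $n\le3$. Section \ref{s-fiber} contains our substitute. To each smooth fiber of $X_\bp\ra\Delta$ we assign a number $\mathcal W$, which is a version of Donaldson's functional \cite{D85} for the tangent bundle restricted to that fiber. Onofri's inequality shows that $\mathcal W$ is a sum of three non-negative terms. Self-duality shows that $\mathcal W$ is subharmonic, with total mass fixed by the signature. Together these bound $\mathcal W$ by an explicit sum of Green functions of the disc.

In Section \ref{s-higher} we combine this bound with estimates of Chen and Cheng \cite{CC1,CC2} to control all derivatives of the metric. Section \ref{s-cpt} passes from $X_\bp$ to the compact four-manifold. Section \ref{s-circle} treats circle-invariant realizations, and Section \ref{s-thms} completes the proofs.

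We add two comments on the scope of the results. For $n\ge5$ a general twistor space has no fundamental divisor, and we do not prove that the whole moduli space is connected. Also, Theorem \ref{thm-conn} allows arbitrary fundamental divisors, whereas Theorem \ref{thm-inv} concerns those whose singular fibers have two components.

\vspace{3mm}
\noindent{\bf Notations and conventions.}
From now on $M$ is $n\CP^2$ with its orientation reversed. Thus our metrics are anti-self-dual, the signature is $-n$, and $Z$ is the unit sphere bundle of $\Lambda^+$ \cite{AHS}. Norms on $\Lambda^+$ are scaled so that K\"ahler forms have length one. We write $\sigma$ for real structures and $\Theta$ for the tangent sheaf of $Z$. We put
$$\nu=\frac{2i\,dw\wedge d\ol w}{(1+|w|^2)^2},\qquad \varrho=1-|z|^2,\qquad \psi_0=\log\frac2{\varrho^2},\qquad \omega_\Delta=e^{\psi_0}\,i\,dz\wedge d\ol z.$$
The forms $\nu$ and $\omega_\Delta$ have curvature $1$ and $-1$, and $(\psi_0)_{z\ol z}=e^{\psi_0}$. The projection to the $z$-coordinate is $\pi$, and $X_z=\pi^{-1}(z)$.

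\section{Fundamental divisors and the associated K\"ahler metrics}\label{s-kahler}

Let $g_M$ be an anti-self-dual metric on $M$ with $|F|\ne\emptyset$. Since $b^+(M)=0$, its conformal class has positive scalar curvature \cite{G}. As $F$ is real, there is a real member $S\in|F|$. Its structure is known \cite{PP,P92,Kr}.

\begin{prop}\label{prop-str}
(i) If $S$ is irreducible, it is obtained from $Q$ by $n$ successive blow-ups at conjugate pairs of points, none of which lies over $|z|=1$. The twistor lines in $S$ are exactly the fibers over $|z|=1$.

(ii) Otherwise $S=D+\ol D$, where $D$ and $\ol D$ meet transversally along a twistor line $L$. The surface $D$ is obtained from $\CP^2$ by $n$ successive blow-ups away from a line, which is $L$.
\end{prop}

We also recall the following from \cite{Hi80,Pon}. A real section of $F$ corresponds to a self-dual two-form $\phi$ solving the twistor equation
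\begin{equation}\label{eqn-tw}
\nabla_Y\phi=(Y^\flat\wedge\alpha)^+\quad\mbox{for all vectors }Y,
\end{equation}
where $\alpha$ is some one-form. Its divisor is $S=\{(x,j):\phi(x)\in\mathbf Rj\}$. Off the zero set $\Gamma$ of $\phi$, the metric $g=|\phi|^{-2}g_M$ is scalar-flat K\"ahler, with K\"ahler form $\omega=|\phi|^{-3}\phi$. Every K\"ahler metric in the conformal class, on any open set, arises in this way.

In case (i) the set $\Gamma$ is a circle, and we put $X=\pi^{-1}(\Delta)$. In case (ii) it is a point, and we put $X=D\backslash L$. For a suitable sign of $\phi$, the twistor projection identifies $X$ biholomorphically with $M\backslash\Gamma$. In case (i) we always scale $\phi$ so that the fibers of $\pi$ have area $4\pi$.

\begin{lemma}\label{lemma-asy1}
In case (i) put $\omega_0=\omega_\Delta+\nu$. Then $|\nabla^k(\omega-\omega_0)|=O(\varrho)$ for all $k$, where the norm and the connection are those of $\omega_0$.
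\end{lemma}

\noindent Proof.
Since $S$ is smooth, $\alpha\ne0$ along $\Gamma$. By (\ref{eqn-tw}), $\nabla\phi$ is then a similarity from the normal space of $\Gamma$ onto $\Lambda^+$. So near a point of $\Gamma$ we can complete the components of $\phi$ in an orthonormal frame to coordinates $(s,\phi)$ such that
$$g_M=\kappa(s)^2\left(ds^2+|d\phi|^2\right)+O(|\phi|).$$
Write $\phi=rj$ with $j\in S^2$. Then $(s,r,j)$ are coordinates on $S$, and $X=\{r>0\}$.

In the coframe $ds/r$, $dr/r$, $dj$, the coefficients of $g$ and of the complex structure are smooth up to $r=0$. The boundary value of $g$ is
$$\kappa^2\left(\frac{ds^2+dr^2}{r^2}+|dj|^2\right).$$
By (\ref{eqn-tw}) the boundary value of the complex structure preserves the two factors. We may suppose that $(ds+i\,dr)/r$ has type $(1,0)$ there.

Let $\zeta$ be an upper half-plane coordinate on $\Delta$. The boundary fibers are twistor lines, so $\zeta=x(s)+r\zeta_1(s,j)+O(r^2)$. As $d\zeta/r$ has type $(1,0)$, we get $\zeta_1=ix'(s)$. Hence $d\zeta/\mathrm{Im}\,\zeta$ has boundary value $(ds+i\,dr)/r$.

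On each boundary fiber the map $j\mapsto w$ is conformal and commutes with the antipodal maps, so it is an isometry. The area normalization therefore gives $\kappa=1$. Thus $\omega$ and $\omega_0$ have the same boundary value in our coframe. Their difference is $r$ times a form with smooth coefficients, and $r$ is comparable to $\varrho$.
\proofend

\begin{lemma}\label{lemma-asy2}
In case (ii) choose affine coordinates $\zeta$ on $\CP^2\backslash L=\mathbf C^2$ so that $\sigma$ acts on $L$ by taking orthogonal complements. Let $\omega_0$ be the standard flat form. After scaling $\phi$, we have $|\partial^k(\omega-\omega_0)|=O(|\zeta|^{-1-k})$ for all $k$.
\end{lemma}

\noindent Proof.
Take normal coordinates $x$ at the point $\Gamma$. Since $S$ has a normal crossing along $L$, the Taylor series of $\phi$ begins with a non-zero quadratic term $\phi_2$. This term solves the flat twistor equation and defines a conjugate pair of planes in $\CP^3$. So in the coordinates $y=x/|x|^2$ the K\"ahler structure is a constant one up to an error $O(|y|^{-1})$, which is smooth in $1/|y|$ and $y/|y|$.

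The derivative of the projection $D\ra M$ normal to $L$ depends only on $\phi_2$. As in the flat case, the projection therefore induces a diffeomorphism between the real blow-ups of $D$ along $L$ and of $M$ at $\Gamma$. Hence $\zeta=\zeta_1(y)+O(1)$, with $\zeta_1$ homogeneous of degree one. The map $\zeta_1$ is holomorphic for the constant structure, so it is linear. The condition on $\sigma$ makes it a similarity.
\proofend

In case (i) there is a convenient metric on $M$. Put $t=-\log|z|$. Fix a smooth positive function $\chi$ on $\Delta$ which equals $t$ for $|z|\ge1/2$.

\begin{lemma}\label{lemma-hat}
The metric $\hat g=\chi^2g$ extends to a smooth metric on $M$, which is scalar-flat near $\Gamma$. A realization of $\bp$ is determined up to isomorphism by its K\"ahler form on $X_\bp$.
\end{lemma}

\noindent Proof.
The function $t$ is pluriharmonic near infinity and $g$ is scalar-flat. So $t/|\phi|$ is annihilated by the conformal Laplacian of $g_M$ in a punctured neighborhood of $\Gamma$. It lies between two positive constants, and $\Gamma$ has codimension three. Hence it extends smoothly, which proves the first claim.

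It follows that $(M,\hat g)$ is the metric completion of $(X,\chi^2g)$. If two realizations have the same K\"ahler form, the identity of $X_\bp$ thus extends to a smooth isometry. Its lift to the twistor spaces respects the embeddings of $X_\bp$, hence those of $S_\bp$.
\proofend

\section{Deformations keeping a fundamental divisor}\label{s-def}

The group $H^1(Z,\Theta(-S))$ classifies first order deformations of $Z$ which contain the trivial deformation of $S$.

\begin{prop}\label{prop-van}
For every real $S\in|F|$ we have $H^q(\Theta(-S))=0$ for $q\ne1$, and $\dim H^1(\Theta(-S))=n$. If $S$ is irreducible, the variation of $[\omega]$ maps the real part of $H^1(\Theta(-S))$ isomorphically onto the space of classes in $H^2(X,\mathbf R)$ which vanish on a fiber.
\end{prop}

\noindent Proof.
Twistor lines have normal bundle $O(1)^{\oplus2}$, and $F$ has degree two on them. So a section of $\Theta(-S)$ is a holomorphic vector field tangent to all twistor lines. It induces the zero conformal vector field, and therefore vanishes. The group $H^3(\Theta(-S))$ is dual to $H^0(\Omega^1(-S))$, which vanishes by negativity on twistor lines. From $c_1^3=16(4-n)$, $c_1c_2=24$ and $c_3=2n+4$ we get
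$$\sum_q(-1)^qh^q(\Theta(-S))=\frac{c_1^3}8-\frac{5c_1c_2}{12}+\frac{c_3}2=-n .$$
So it suffices to show that the variation of $[\omega]$ is injective, since in both cases it takes values in a space of dimension $n$.

Take a real class in $H^1(\Theta(-S))$ and the associated deformation modulo $\varepsilon^2$. The twistor lines move with it, as their normal bundles have no $H^1$. We obtain smooth variations of $g_M$, of $\phi$, and of the projection $S\ra M$. These give a closed real $(1,1)$-form $\dot\omega$ on the fixed complex surface $X$, solving the linearized scalar-flat equation.

The proofs of Lemmas \ref{lemma-asy1} and \ref{lemma-asy2} only compare leading coefficients, so they apply modulo $\varepsilon^2$. The form $\omega_0$ depends only on $(S,\sigma)$. With our scaling of $\phi$ we therefore have $\dot\omega=O(\varrho)$ in case (i) and $\dot\omega=O(|\zeta|^{-1})$ in case (ii). Here and below such bounds include the corresponding ones for derivatives.

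Suppose $[\dot\omega]=0$. Since $H^1(X,O)=0$, we can write $\dot\omega=\ddb f$. The linearized equation is
\begin{equation}\label{eqn-lich}
\mathcal D^*\mathcal Df=0,\qquad\mbox{where }\mathcal Df=\ol\partial\nabla^{1,0}f .
\end{equation}
We show that $\dot\omega=0$. We may change $f$ by pluriharmonic functions.

In case (i), near the boundary $f$ differs from its fiberwise mean $f_0(z)$ by $O(\varrho)$, and $(f_0)_{z\ol z}=O(\varrho^{-1})$. We have $(\varrho^{3/4})_{z\ol z}\le-\frac3{16}\varrho^{-5/4}$. Using this barrier and subtracting a harmonic function of $z$, we arrange that $f=O(\varrho^{3/4})$. Then $f$ and its derivatives are square integrable, and (\ref{eqn-lich}) gives $\mathcal Df=0$. The holomorphic function $dz(\nabla^{1,0}f)$ tends to zero at infinity, so it vanishes. Hence $\nabla^{1,0}f$ is a holomorphic map $\Delta\ra\mathfrak{sl}_2(\mathbf C)$. It tends to zero at the boundary, so it vanishes too.

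In case (ii) put $r=|\zeta|$, fix $0<\delta<1$, and let $\triangle_0$ be the flat Laplacian. Let $\tilde f$ be a smooth function on $\mathbf C^2$ equal to $f$ for large $r$. There is $f_1=O(r^{1+\delta})$ with $\triangle_0f_1=\triangle_0\tilde f$. The coefficients of $\ddb(\tilde f-f_1)$ are harmonic and decay, so they vanish. We may thus assume $f=O(r^{1+\delta})$.

Now (\ref{eqn-lich}) gives $\triangle_0^2\tilde f=O(r^{-4+\delta})$, so $f$ is a linear function plus $O(r^\delta)$. Subtract the linear function. Then $\triangle_0^2\tilde f=O(r^{-5+\delta})$, and convolution with the fundamental solution shows
$$f=b\log r+b'+O(r^{-1+\delta}).$$
Integrating (\ref{eqn-lich}) over large domains gives $b=0$. After subtracting $b'$ we can integrate by parts and get $\mathcal Df=0$. A decaying holomorphic vector field on $\mathbf C^2$ is zero.

Thus $\dot\omega=0$ in both cases. Let $Y$ be the variation of the projection $S\ra M$, regarded as a bounded vector field on $M\backslash\Gamma$. The vanishing of $\dot\omega$ says that $\dot g_M+\mathcal L_Yg_M$ is pure trace off $\Gamma$. Since $Y$ is bounded and $\Gamma$ has codimension at least three, this holds on $M$ in the sense of distributions. The conformal Killing operator has injective symbol, so $Y$ is smooth on $M$. After correcting by $Y$, the conformal structure and the projection are both constant. So are $Z$ and the embedding of $S$, and our class is zero.
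\proofend

We now apply the deformation theory of embeddings \cite{Hor,Ran}. Let $\{S_b\}_{b\in B}$ be a flat deformation of $S$ over a smooth germ, with a real structure. Consider deformations of $Z$ together with an embedding of $S_b$. A complete family of these is given by the relative Douady space of embeddings into the Kuranishi family of $Z$. Relative to $B$, the infinitesimal automorphisms, the tangent vectors and the obstructions lie in $H^q(\Theta(-S))$ for $q=0,1,2$.

By Proposition \ref{prop-van} there is therefore a universal family, whose base $\tilde B$ is smooth over $B$ of relative dimension $n$. By universality it has a real structure, and $\tilde B^\sigma\ra B^\sigma$ is a submersion. The members over $\tilde B^\sigma$ are small real deformations of $Z$, hence twistor spaces of $M$. They contain $S_b$ as a fundamental divisor, because $H^1(O_Z)=0$.

We say that realizations {\em converge} if, after applying diffeomorphisms of $M$, the conformal structures and the embeddings converge in $C^\infty$.

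\begin{prop}\label{prop-local}
(i) A realization $R$ of $\bp$ belongs to a real-analytic family $R(\bp')$ of realizations of all $\bp'$ near $\bp$. If realizations $R_k$ of $\bp_k$ converge to $R$, then $R_k\simeq R(\bp_k)$ for large $k$.

(ii) Every pair $(Z,S)$, with $S\in|F|$ real, can be deformed through such pairs to a realization of some $\bp\in\mathcal P_n$.
\end{prop}

\noindent Proof.
(i) Let $B^\sigma$ be the space of points $(z_j,w_j)_j$. By Proposition \ref{prop-van}, the areas of the $E_j$ complete $\tilde B^\sigma\ra B^\sigma$ to a local diffeomorphism $\tilde B^\sigma\ra\mathcal P_n$. This gives the family. The last assertion is the completeness of the Kuranishi family, constructed $\sigma$-equivariantly, and of the Douady space.

(ii) Suppose $S$ is reducible. By Proposition \ref{prop-str} it is a real blow-up, at smooth points, of a conjugate pair of planes in $\CP^3$. Deform this pair to a smooth real quadric, and extend the centers of the blow-ups to conjugate pairs of sections. We get a real smoothing of $S$, and it lifts to $\tilde B^\sigma$. So we may assume that $S$ is irreducible.

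Now move the centers of $S\ra Q$ slightly, so that they lie on distinct fibers, and lift again. The fibers over $|z|=1$ remain twistor lines. Both components of each singular fiber have positive area, so $0<a_j<1$.
\proofend

\section{How to control the metric along the fibers}\label{s-fiber}

We start with a local computation. Let $\omega$ be a scalar-flat K\"ahler form on $U\times\CP^1$, where $U\subset\mathbf C$ is a disc, with fibers of area $4\pi$. Write
\begin{equation}\label{eqn-form}
\omega=e^\lambda\,\frac{2i\,(dw-\xi dz)\wedge\ol{(dw-\xi dz)}}{(1+|w|^2)^2}+e^c\,i\,dz\wedge d\ol z=\nu+\ddb v .
\end{equation}
Thus $\omega$ restricts to $e^\lambda\nu$ on each fiber, $e^{-c}=|dz|^2$, and $\partial_z+\xi\partial_w$ is orthogonal to the fibers.

Integrals without a specified domain are taken over $X_z$, and are functions of $z$. For real functions put $I(f,h)=\int i\partial f\wedge\ol\partial h$ and $I(f)=I(f,f)$. Then $\int f(\omega-\nu)=-I(f,v)$. Onofri's inequality \cite{On} states that
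\begin{equation}\label{eqn-onofri}
4\pi\log\left(\frac1{4\pi}\int e^f\nu\right)\le\int f\nu+\frac12I(f).
\end{equation}

\begin{definition}{\em We define functions of $z$ by
\begin{gather*}
\mathcal A=\int\lambda\,\nu+\frac12I(\lambda),\qquad
\mathcal K=\int\lambda\,\omega-\frac12I(v),\\
\mathcal W=\mathcal A+\frac12I(c)+\int e^{-c}|\xi_{\ol w}|^2\,\omega,\\
u=\frac1{4\pi}\int c\,\omega,\qquad \psi=u+\frac{\mathcal K}{4\pi}.
\end{gather*}}
\end{definition}

By (\ref{eqn-onofri}) we have $\mathcal A\ge0$. Expanding gives
\begin{equation}\label{eqn-AK}
\mathcal A-\mathcal K=\tfrac12I(\lambda+v).
\end{equation}
Jensen's inequality and (\ref{eqn-onofri}) for $f=-v$ give $\int(\lambda+v)\omega\ge\int v\nu-\frac12I(v)$, which says $\mathcal K\ge0$. Hence
\begin{equation}\label{eqn-order}
0\le\mathcal K\le\mathcal A\le\mathcal W .
\end{equation}

None of these functions depends on the holomorphic trivialization of the $\CP^1$-bundle. Indeed, Onofri's functional $\mathcal A$ is M\"obius invariant, and $\lambda+v$ is the Ricci potential of the fiber. The last term of $\mathcal W$ is the energy of the second fundamental form of the fiber. On $\Delta$, the functions $\mathcal W$, $u-\psi_0$ and $\psi-\psi_0$ are also unchanged by automorphisms of the disc.

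The next identity is the source of all our estimates.

\begin{prop}\label{prop-sub}
Let $p_1$ be the first Pontryagin form of $\omega$. Then
$$\ddb\,\mathcal W=-2\pi^2\,\pi_*(p_1)\ \ge\ 0 .$$
\end{prop}

\noindent Proof.
Let $T_1$ be the tangent bundle along the fibers, and $T_2=T/T_1$. Let $r_1,r_2$ be $i$ times the curvatures of their induced metrics, so that
$$r_1=\nu-\ddb\lambda,\qquad r_2=-\ddb c .$$
Let $\beta$ be the second fundamental form, a $(1,0)$-form with values in $\mathrm{Hom}(T_1,T_2)$. Put $\eta=i\beta\wedge\beta^*\ge0$. With $e=\partial_z+\xi\partial_w$, the K\"ahler condition gives
\begin{equation}\label{eqn-beta}
\langle\nabla_w\partial_w,e\rangle=-\ol{\xi_{\ol w}}\,|\partial_w|^2,\qquad \langle\nabla_e\partial_w,e\rangle=\partial_w(e^c).
\end{equation}
So $\eta$ restricts to $e^{-c}|\xi_{\ol w}|^2\omega$ on each fiber.

Let $R$ be the curvature of $T$, and $\nabla'$ the $(1,0)$-part of the covariant exterior derivative. The diagonal entries of $iR$ are $r_1+\eta$ and $r_2-\eta$. The off-diagonal entries of $R$ are $\ol\partial\beta$ and $-\nabla'\beta^*$. Since $\eta^2=0$,
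$$\tr(iR)^2=r_1^2+r_2^2+2(r_1-r_2)\wedge\eta+2\,\ol\partial\beta\wedge\nabla'\beta^*.$$
On the other hand, $\nabla'\beta=0$ and $\ol\partial\beta^*=0$ imply
$$\ddb\eta=(r_2-r_1)\wedge\eta-\ol\partial\beta\wedge\nabla'\beta^* .$$
Therefore $4\pi^2p_1=\tr(iR)^2=r_1^2+r_2^2-2\,\ddb\eta$.

Now $r_1^2=\ddb(-2\lambda\nu+\lambda\,\ddb\lambda)$ and $r_2^2=\ddb(c\,\ddb c)$. Integrating along the fibers gives $\pi_*r_1^2=-2\,\ddb\mathcal A$ and $\pi_*r_2^2=-\ddb I(c)$. This proves the identity. Finally $p_1$ is a positive multiple of $(|W^+|^2-|W^-|^2)\omega^2$, and $W^+=0$.
\proofend

The function $\mathcal W$ also measures how far $\psi$ is from solving Liouville's equation.

\begin{prop}\label{prop-liou}
We have $\psi_{z\ol z}>0$ and $\left|\log\psi_{z\ol z}-\psi\right|\le\mathcal W/2\pi$.
\end{prop}

\noindent Proof.
Scalar-flatness means $(\nu-\ddb(\lambda+c))\wedge\omega=0$. Integrating along the fibers, we get $\ddb\int(\lambda+c)\omega=\ddb\int v\nu$. Also
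$$\tfrac12\pi_*\omega^2=\tfrac12\,\ddb\int v(\omega+\nu)=\ddb\left(\int v\nu-\tfrac12I(v)\right).$$
Hence $4\pi\,\ddb\psi=\frac12\pi_*\omega^2$, that is,
$$\psi_{z\ol z}=\frac1{4\pi}\int e^c\omega=\frac1{4\pi}\int e^{\lambda+c}\nu .$$
Jensen's inequality gives $\log\psi_{z\ol z}\ge u\ge\psi-\mathcal W/4\pi$. For the other direction apply (\ref{eqn-onofri}) to $\lambda+c$, and use (\ref{eqn-AK}) and (\ref{eqn-order}):
\begin{align*}
4\pi\log\psi_{z\ol z}&\le\mathcal A+4\pi u+I(c,\lambda+v)+\tfrac12I(c)\\
&\le4\pi u+2\mathcal A-\mathcal K+I(c)\ \le\ 4\pi\psi+2\mathcal W .
\end{align*}
\proofend

We return to a realization of $\bp$. The above functions are defined on $\Delta\backslash\{z_1,\dots,z_n\}$. Put
$$G_\zeta(z)=\log\left|\frac{1-\ol\zeta z}{z-\zeta}\right|,\qquad G=\sum_jG_{z_j}.$$

\begin{prop}\label{prop-key}
Every realization of $\bp\in\mathcal P_n$ satisfies
$$0\le\mathcal W\le6\pi n\,G,\qquad|\psi-\psi_0|\le3n\,G .$$
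\end{prop}

\noindent Proof.
By Lemma \ref{lemma-asy1}, $\psi-\psi_0\ra0$ at $\partial\Delta$. Since $\int\lambda\nu=\int(\lambda+1-e^\lambda)\nu$, every term of $\mathcal W$ is quadratic in $\omega-\omega_0$. So $\mathcal W=O(\varrho^2)$.

The form $p_1$ is conformally invariant, and $\int_Mp_1=-3n$. Thus $\mu=-2\pi\,\pi_*(p_1)$ is a positive measure on $\Delta$ of mass $6\pi n$. As $\ddb G_\zeta=-\pi\delta_\zeta$, Proposition \ref{prop-sub} shows that $\mathcal W+\int_\Delta G_\zeta\,d\mu(\zeta)$ is harmonic off the $z_j$. It is non-negative, so B\^ocher's theorem gives
$$\mathcal W+\int_\Delta G_\zeta\,d\mu(\zeta)=\sum_jm_jG_{z_j}+h,$$
where $m_j\ge0$ and $h$ is harmonic on $\Delta$. The minimum principle gives $h\ge0$.

The mean of $G_\zeta$ over $|z|=r$ is $\min(-\log r,-\log|\zeta|)$. Taking means and letting $r\ra1$, we find $h(0)=0$, so $h=0$. Dividing the means by $-\log r$ before taking the limit, we find $\sum m_j=\mu(\Delta)=6\pi n$. This proves the first estimate.

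The fiber over $z_j$ has one node. In suitable coordinates there, $z-z_j=xy$ and $c=-\log(|x|^2+|y|^2)+O(1)$. So $u$ is bounded near $z_j$, by a constant which may depend on the realization. Also $0\le\mathcal K/4\pi\le\frac32nG$. Hence $\psi-\psi_0-3nG$ tends to $-\infty$ at each $z_j$, and to $0$ at $\partial\Delta$. At a positive maximum, Proposition \ref{prop-liou} would give
$$\psi_{z\ol z}\ge e^{\psi-3nG}>e^{\psi_0}=(\psi_0+3nG)_{z\ol z},$$
which is impossible. In the same way $\psi-\psi_0+3nG$ tends to $+\infty$ at each $z_j$ and has no negative minimum.
\proofend

\section{Estimates of higher derivatives}\label{s-higher}

We use two results of Chen and Cheng, stated here for surfaces. The numbers refer to the arXiv versions.

\begin{prop}\label{prop-CC}
(i) {\rm(\cite[Proposition 6.1]{CC1})} Let $\omega$ be a scalar-flat K\"ahler form on a ball in $\mathbf C^2$, and $\omega_1$ the flat form. Suppose $\tr_{\omega_1}\omega$ and $\tr_\omega\omega_1$ are bounded in $L^p$ for some $p>6$. Then $\omega$ is uniformly equivalent to $\omega_1$ on a smaller ball.

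(ii) {\rm(\cite[Theorem 1.6 and \S3]{CC2})} Let $(Y,\omega_1)$ be a compact K\"ahler surface. K\"ahler forms $\omega\in[\omega_1]$ with bounded scalar curvature and bounded entropy $\int_Y\log(\omega^2/\omega_1^2)\,\omega^2$ are uniformly equivalent to $\omega_1$.
\end{prop}

Where $\omega$ is scalar-flat, uniform equivalence gives interior bounds for all derivatives by elliptic regularity (see \cite[Proposition 1.1]{CC1}).

Proposition \ref{prop-key} controls each fiber only up to M\"obius transformations. Our task is to choose these holomorphically in $z$.

Let $\omega$ be as in (\ref{eqn-form}), over a plane domain $U$. We call $\omega$ {\em controlled} over $U$ if $\mathcal W\le\Lambda$ and $|u|\le\Lambda$ there, for a given constant $\Lambda$. Constants $C$ below may depend on $\Lambda$ and on an exponent $p<\infty$. Norms $\|\cdot\|_p$ are taken on a fiber with respect to $\nu$. We put $\Xi=\xi\partial_w$, and write $x=(x_1,x_2,x_3)$ for the standard embedding of $\CP^1$ in $\mathbf R^3$.

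Let $H(z)$ be the conformal barycenter \cite{DE} of the measure $\omega|_{X_z}$. It is the unique positive Hermitian form on $\mathbf C^2$ of determinant one which minimizes $\int\log H(\tilde w,\tilde w)\,\omega$, where $\tilde w$ is a unit vector representing $w$. It is smooth in $z$. Under a change of trivialization by a holomorphic map to $SL_2(\mathbf C)$, it transforms as a Hermitian metric on a rank two bundle. We have $H(z)=1$ exactly when $\int x\,\omega=0$.

\begin{lemma}\label{lemma-fiber}
Suppose $\omega$ is controlled and $H(z_0)=1$. Then on $X_{z_0}$
$$\|e^{\pm\lambda}\|_p+\|e^{\pm c}\|_p\le C.$$
If also $dH(z_0)=0$, then $\|\Xi\|_p\le C$ and $|H_{z\ol z}(z_0)|\le C$. Consequently the curvature of the Hermitian metric $H$ is bounded on $U$.
\end{lemma}

\noindent Proof.
Since $\int xe^\lambda\nu=0$, Aubin's improvement of (\ref{eqn-onofri}) applies \cite{Au}. It allows any coefficient larger than $\frac14$ in place of $\frac12$, at the cost of an additive constant. So $0\le\int\lambda\nu+\frac38I(\lambda)+C$. With $\mathcal A\le\Lambda$ this bounds $I(\lambda)$ and $|\int\lambda\nu|$. Applying (\ref{eqn-onofri}) to $\pm p\lambda$ bounds $\|e^{\pm\lambda}\|_p$.

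Next, $I(c)\le2\Lambda$. By the Poincar\'e inequality, the $\nu$-mean of $c$ differs from $u$ by at most $C$. So (\ref{eqn-onofri}) bounds $\|e^{\pm c}\|_p$ as well.

Now assume $dH(z_0)=0$. Write $H=\exp(b)$, identifying traceless Hermitian matrices with $\mathbf R^3$. Then
$$\log H(\tilde w,\tilde w)=b\cdot x+\tfrac12\left(|b|^2-(b\cdot x)^2\right)+O(|b|^3).$$
Put $y=\int x\,\omega$ and $A=\int(1-x\otimes x)\,\omega$. The equation of the barycenter reads $y+Ab=O(|b|^2)$. Hence at $z_0$
\begin{equation}\label{eqn-bary}
y_z=0,\qquad y_{z\ol z}=-A\,b_{z\ol z}.
\end{equation}
Here $A\ge C^{-1}$, by the bound on $e^{-\lambda}$. On the other hand, (\ref{eqn-form}) and $\ddb x=-x\nu$ give
\begin{equation}\label{eqn-y}
y_z=\int\Xi(x)\,\omega,\qquad y_{z\ol z}=-\int x\,v_{z\ol z}\,\nu=-\int x\left(e^c+e^\lambda|\Xi|^2\right)\nu .
\end{equation}

The last term of $\mathcal W$ and H\"older's inequality bound $\|\ol\partial\Xi\|_q$ for every $q<2$. By the elliptic estimate and the Sobolev inequality, $\Xi=\Xi_0+\Xi_1$ with $\Xi_0$ holomorphic and $\|\Xi_1\|_p\le C$.

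The $(1,0)$-gradients of $x_1,x_2,x_3$ with respect to $\nu$ span the holomorphic vector fields. So $y_z=0$ implies $\int\langle\Xi,\Xi_0\rangle_\nu\,\omega=0$. It follows that
$$\int|\Xi_0|^2\omega\le\int|\Xi_1|^2\omega\le C.$$
As $e^{-\lambda}$ is bounded in $L^1$ and $\Xi_0$ lies in a fixed finite-dimensional space, $\Xi_0$ is bounded. Thus $\|\Xi\|_p\le C$. Now (\ref{eqn-bary}) and (\ref{eqn-y}) bound $b_{z\ol z}$.

For the last statement, note that at any point there is a holomorphic frame with $H=1$ and $dH=0$. In it the curvature is $-H_{z\ol z}$.
\proofend

\begin{lemma}\label{lemma-gauge}
Suppose $\omega$ is controlled over $U$, and $H$ is bounded in the given trivialization. Then over compact subsets of $U$ the form $\omega$ is uniformly equivalent to $\omega_1=\nu+i\,dz\wedge d\ol z$, with all derivatives bounded.
\end{lemma}

\noindent Proof.
First we bound $dH$ in $L^p_{\rm loc}$. Since the curvature of $H$ is bounded, radial parallel transport gives a unitary frame with bounded connection form. On a disc of definite small radius, the Cauchy integral then gives a holomorphic frame which is uniformly close to it, and bounded relative to it in $W^{1,p}$. The transition matrix from this frame to the given one is holomorphic and bounded. The bound on $dH$ follows.

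At a point $z_0$ we can reach $H=1$, $dH=0$ by a change of trivialization $\gamma(z)$, with $\gamma(z_0)$ bounded and $|\gamma'(z_0)|\le C|dH(z_0)|$. So Lemma \ref{lemma-fiber} gives, in the original trivialization,
$$\|e^{\pm\lambda}\|_p+\|e^{\pm c}\|_p\le C,\qquad\|\Xi\|_p\le C(1+|dH|).$$
We have $\tr_{\omega_1}\omega=e^\lambda+e^c+e^\lambda|\Xi|^2$ and $\tr_\omega\omega_1=e^{-\lambda-c}\,\tr_{\omega_1}\omega$. Both are therefore bounded in $L^p_{\rm loc}$ for every $p$, and Proposition \ref{prop-CC} (i) applies.
\proofend

Let $\mathbf D$ be the closed unit disc. Let $X^0=\mathbf D\times\CP^1$, and let $X^1$ be its blow-up at $(0,0)$, with exceptional curve $E$.

\begin{prop}\label{prop-higher}
(i) Let $\omega$ be a controlled scalar-flat K\"ahler form on $X^0$. After a holomorphic change of trivialization, it is uniformly equivalent to a fixed form over $|z|\le1/3$, with all derivatives bounded.

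(ii) The same holds on $X^1$, if $\omega$ is controlled over $1/4\le|z|\le1$ and the area of $E$ is fixed.
\end{prop}

\noindent Proof.
A smooth positive Hermitian matrix function on $\partial\mathbf D$ factors as $\gamma^*\gamma$, with $\gamma$ holomorphic and invertible on the disc and smooth up to the boundary (see \cite{D92}). So we can choose the trivialization of $X^0$ so that $H=1$ on $\partial\mathbf D$. In case (ii) a constant rotation brings the blown-up point back to $(0,0)$.

Consider the volume form
$$\Omega=\frac{2i\,dw\wedge d\ol w\wedge i\,dz\wedge d\ol z}{k+2|w|^2+|w|^4},\qquad k=1\mbox{ on }X^0,\quad k=|z|^2\mbox{ on }X^1 .$$
It is smooth and positive, and its Ricci form is semi-positive. Put $\Phi=\log(\omega^2/2\Omega)$. Scalar-flatness gives
\begin{equation}\label{eqn-Phi}
\ddb\Phi\wedge\omega=\mathrm{Ric}(\Omega)\wedge\omega\ge0 .
\end{equation}
Hence $\int\Phi\,\omega$ is a subharmonic function of $z$. Over the controlled region it equals $\int\lambda\,\omega$ up to a bounded error. It is bounded above on $\partial\mathbf D$ by Lemma \ref{lemma-fiber}, hence on $\mathbf D$.

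So $\int\lambda e^\lambda\nu\le C$ over the controlled region. Measures of mass $4\pi$ with this entropy bound form a weakly compact set of atomless measures, and their barycenters are bounded \cite{DE}. Lemma \ref{lemma-gauge} now proves (i). In case (ii) it gives uniform $C^\infty$ bounds over $1/3\le|z|\le3/4$. By (\ref{eqn-Phi}) and the maximum principle, $\Phi\le C$ over $|z|\le3/4$.

To finish (ii) we extend $\omega$ to the blow-up $Y$ of $\CP^1\times\CP^1$ at $(0,0)$. Over $1/3\le|z|\le3/4$ write $\omega=\nu+\ddb v'+\pi^*\alpha$, where $v'$ has mean zero on each fiber. Both $v'$ and $\alpha$ are bounded in $C^\infty$. Fix a cut-off function $\kappa(z)$ equal to $1$ for $|z|\le1/2$ and to $0$ for $|z|\ge2/3$. Fix a form $\alpha_0\ge0$ on $\CP^1$ which vanishes for $|z|\le2/5$ and is positive for $|z|\ge1/2$. The form
$$\omega'=\nu+\ddb(\kappa v')+\pi^*(\kappa\alpha+T\alpha_0)$$
extends $\omega$ from $|z|\le2/5$ to $Y$. It is uniformly positive on the fibers over $|z|\ge1/3$. So it is uniformly positive over that region once $T$ exceeds a definite constant.

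The volume of $\omega$ over $|z|\le3/4$ is bounded. We can therefore choose a bounded $T$ for which the total volume of $\omega'$ is a prescribed large number. This number and the areas of $E$ and of a fiber determine $[\omega']$. The scalar curvature of $\omega'$ is bounded, and its volume form is bounded above. Proposition \ref{prop-CC} (ii) completes the proof.
\proofend

\section{Behavior of the metrics near the circle and compactness}\label{s-cpt}

In this section the $z_j$ and $a_j$ are fixed and the $w_j$ vary. All constants are independent of the $w_j$ and of the realization.

By Propositions \ref{prop-key} and \ref{prop-higher}, each compact subset of $\Delta$ is covered by finitely many fixed discs over which $g$ is uniformly bounded in $C^\infty$, in suitable trivializations. It remains to study the metric $\hat g$ of Lemma \ref{lemma-hat} near $\Gamma$.

\begin{lemma}\label{lemma-flat}
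As $t\ra0$ we have $t^2|\Rm_{\hat g}|_{\hat g}\ra0$ and $|dt|_{\hat g}\ra1$, uniformly over all realizations.
\end{lemma}

\noindent Proof.
Take any sequence of realizations and points $\zeta_k\ra\partial\Delta$. Apply automorphisms of $\Delta$ which move $\zeta_k$ to $0$. By Proposition \ref{prop-key}, $\mathcal W\ra0$ and $u\ra\psi_0$ uniformly on compact sets. By Proposition \ref{prop-higher} (i), a subsequence of the metrics converges smoothly over a neighborhood of $0$, in suitable trivializations.

The limit has $\mathcal W=0$. Hence $c=\psi_0$ and $\xi_{\ol w}=0$, and (\ref{eqn-beta}) gives $\beta=0$. So the limit is locally a Riemannian product. Its base is hyperbolic, and since it is scalar-flat its fiber is the unit sphere.

After passing to a further subsequence, the functions $t/t(\zeta_k)$ converge to the height $y$ in some upper half-plane model. Therefore $\hat g/t(\zeta_k)^2$ converges to $dx^2+dy^2+y^2g_{S^2}$. This metric is flat and has $|dy|=1$.
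\proofend

\begin{lemma}\label{lemma-curv}
The curvature of $\hat g$ and all its covariant derivatives are uniformly bounded on $M$.
\end{lemma}

\noindent Proof.
For a scalar-flat anti-self-dual metric, a curvature bound on a ball gives bounds for all derivatives of the curvature on a smaller ball. This follows from the local regularity theorem of \cite[\S3]{TV}, applied to the pull-back of the metric by the exponential map. So it suffices to bound the curvature.

Suppose that $\max|\Rm|=R_k^2\ra\infty$ along a sequence, with the maximum attained at $x_k$. Then $t(x_k)\ra0$. In the rescaled metric $R_k^2\hat g$ the curvature is at most $1$. By the derivative bound, it is at least $1/2$ on a ball about $x_k$ of some fixed radius $\delta$.

Start from a point of $X$ very close to $x_k$, and follow the gradient line of $t$ for rescaled length $\delta/2$. By Lemma \ref{lemma-flat} we reach a point where $R_kt\ge\delta/4$. There $t^2|\Rm_{\hat g}|\ge\delta^2/32$, although $t\ra0$. This contradicts the same lemma.
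\proofend

\begin{prop}\label{prop-cpt}
Let $R_k$ be realizations of $\bp_k\in\mathcal P_n$, all with the same $z_j$ and $a_j$. Then a subsequence converges to a realization.
\end{prop}

\noindent Proof.
The volumes of the metrics $\hat g_k$ are bounded below. Their diameters are bounded above, because $|dt|\ge1/2$ where $t$ is small. By Lemma \ref{lemma-curv} and the Cheeger--Gromov theorem, a subsequence converges smoothly, modulo diffeomorphisms, to an anti-self-dual metric on $M$.

The twistor forms $\phi_k=\chi^3\omega_k$ have norm $\chi$, which is bounded. Equation (\ref{eqn-tw}) has injective symbol, so a subsequence converges smoothly to a twistor form $\phi$. On the zero set of $\phi_k$, the number $|\nabla\phi_k|$ is a universal positive constant; this is the equation $\kappa=1$ in the proof of Lemma \ref{lemma-asy1}. So $\phi$ has a zero at which $\nabla\phi\ne0$. Its divisor $S$ is therefore irreducible, and $(Z_k,S_{\bp_k})$ converges smoothly to $(Z,S)$.

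It remains to see that the markings converge. By Proposition \ref{prop-higher} (ii), the curves $E_j$ subconverge to disjoint $(-1)$-curves in $X\subset S$, of areas $4\pi a_j$. Contract these and their conjugates. We get a real $\CP^1$-bundle without real points, which is $Q$.

This contraction extends to nearby surfaces. On $S_{\bp_k}$ the extension differs from the given map to $Q$ by an element of $\mathrm{Aut}(\Delta)\times SO(3)$. The first components of these elements take a convergent sequence of points of $\Delta$ to $z_1$. So the elements stay in a compact set, and a subsequence converges.
\proofend

\section{Circle-invariant realizations}\label{s-circle}

Suppose $w_1=\dots=w_n=0$. Then the rotations $w\mapsto e^{i\theta}w$ act on $S_\bp$ and commute with $\sigma$.

\begin{prop}\label{prop-LB}
For such $\bp$ there is exactly one realization whose K\"ahler form is invariant under rotations. It is a LeBrun twistor space.
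\end{prop}

\noindent Proof.
We begin with existence. Let $g_\Delta$ be the hyperbolic metric of the disc. Write hyperbolic three-space as $\Delta\times(-1,1)$, with the metric
$$g_3=\frac{g_\Delta}{1-\tau^2}+\frac{d\tau^2}{(1-\tau^2)^2}.$$
Let $V$ be $1$ plus the sum of the Green functions, of flux $2\pi$, at the points $(z_j,2a_j-1)$. Let $\vartheta$ be a connection form with curvature $*dV$. By LeBrun \cite{LB91,LB91b}, the metric
\begin{equation}\label{eqn-LB}
g=(1-\tau^2)\left(Vg_3+V^{-1}\vartheta^2\right)
\end{equation}
is conformal to a LeBrun metric on $M$. It is smooth and scalar-flat K\"ahler off the circle $\Gamma$ which bounds the plane $\tau=0$.

Its twistor form tends to zero along $\Gamma$, so it extends over $M$ and defines an irreducible fundamental divisor. The map to $\Delta$ is holomorphic, with fibers of area $4\pi$. The curve over $\{z_j\}\times[-1,2a_j-1]$ is a $(-1)$-curve of area $4\pi a_j$. Contracting these curves and their conjugates gives an equivariant map to $Q$. The images of the $n$ curves lie on the fixed section $\tau=-1$, which we take to be $w=0$. This is an invariant realization of $\bp$.

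Conversely, let $\omega$ come from an invariant realization. Let $\tau$ be the moment map, equal to $-1$ on the strict transform $C_-$ of $\{w=0\}$. It equals $1$ on $C_+=\{w=\infty\}$. Put $q=|\nabla\tau|^2$.

The bivector $\partial_z\wedge w\partial_w$ is holomorphic on $X_\bp$. It vanishes simply along $C_\pm$ and nowhere else. Up to a constant, the logarithm of its squared norm is $U=c+\log q$. Let $\triangle=\mathrm{div}\,\nabla$. Scalar-flatness gives $\triangle U=0$ off $C_\pm$. The flow of $\nabla\tau$ preserves the bivector, so $\triangle\tau=\langle\nabla U,\nabla\tau\rangle$.

The function
$$h=U-\log(1-\tau^2)-\psi_0$$
is smooth on $X_\bp$, and tends to zero at infinity by Lemma \ref{lemma-asy1}. Using the two identities above and $\triangle\psi_0=2e^{\psi_0-c}$, we find
$$\triangle h-\frac{2\tau}{1-\tau^2}\langle\nabla\tau,\nabla h\rangle=\frac{2q}{1-\tau^2}\left(1-e^{-h}\right).$$
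The strong maximum principle excludes a positive maximum off $C_\pm$. On $C_\pm$ the ratio $q/(1-\tau^2)$ has limit $1$, and the first order term on the left tends to twice the second derivative of $h$ in a normal direction. So a positive maximum is impossible there too. Negative minima are excluded in the same way. Hence $h=0$.

Put $V=(1-\tau^2)/q=e^{c-\psi_0}$. Then
$$g=Vg_\Delta+q^{-1}d\tau^2+q\,\vartheta^2,$$
which has the form (\ref{eqn-LB}). The K\"ahler condition gives $d\vartheta=*dV$ \cite{LB91}. So $V$ is harmonic for $g_3$. It has poles of flux $2\pi$ at the images $(z_j,2a_j-1)$ of the isolated fixed points, and tends to $1$ at infinity. Thus $V$ is the function used above.

Two invariant K\"ahler forms are therefore related by an equivariant biholomorphism $(z,w)\mapsto(z,b(z)w)$, with $b$ holomorphic and nowhere zero on $\Delta$. By Lemma \ref{lemma-asy1}, $|b|\ra1$ at $\partial\Delta$. So $b$ is a constant rotation and the two forms are equal. Lemma \ref{lemma-hat} finishes the proof.
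\proofend

\section{The main theorems}\label{s-thms}

\noindent{\bf Proof of Theorem \ref{thm-inv}.}
Fix the $z_j$ and $a_j$. For $\mathbf w=(w_j)\in(\CP^1)^n$, let $N(\mathbf w)$ be the number of isomorphism classes of realizations.

This number is finite. Otherwise Proposition \ref{prop-cpt} would give a convergent sequence of distinct realizations of one $\bp$, contrary to Proposition \ref{prop-local} (i).

It is also locally constant. Each realization at $\mathbf w$ extends to a local family by Proposition \ref{prop-local} (i). Different realizations have different K\"ahler forms by Lemma \ref{lemma-hat}, so these families remain distinct near $\mathbf w$. Suppose there were further realizations at points $\mathbf w_k\ra\mathbf w$. A subsequence would converge by Proposition \ref{prop-cpt}. It would then eventually belong to one of the local families, which is a contradiction.

Since $(\CP^1)^n$ is connected, $N$ is constant. At $\mathbf w=(0,\dots,0)$ the circle acts continuously on the finite set of K\"ahler forms of realizations. Each of these forms is therefore invariant, and Proposition \ref{prop-LB} gives $N=1$.

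Thus every $\bp$ has a unique realization. Analytic dependence follows from Proposition \ref{prop-local} (i). If all the $w_j$ are equal, a rotation moves them to $0$, and the realization is a LeBrun twistor space.
\proofend

\noindent{\bf Proof of Theorem \ref{thm-conn}.}
Choose a real member of $|F|$. By Proposition \ref{prop-local} (ii), the given structure can be deformed to a realization of some $\bp\in\mathcal P_n$, keeping a fundamental divisor. Now move all the $w_j$ to $0$. By Theorem \ref{thm-inv} the realizations along this path form a continuous family, which ends at a LeBrun metric.

Every structure on the way has a fundamental divisor, hence positive scalar curvature. The last assertion follows because $\mathcal P_n$ is connected.
\proofend

Propositions \ref{prop-sub} and \ref{prop-liou} hold over the smooth fibers of any scalar-flat K\"ahler ruled surface. The essential use of the shape of the singular fibers is in Proposition \ref{prop-higher} (ii), where the anticanonical bundle has to be semi-positive. Deciding which K\"ahler classes occur for arbitrary singular fibers would extend Theorem \ref{thm-inv} to all irreducible fundamental divisors.

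\end{document}
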